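\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Jet}{\operatorname{Jet}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\dy}[1]{\mathsf{#1}^{dy}}

\title{$\mathsf{IP}=\mathsf{PSPACE}$ for Dynamic Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamic reachability, distances, matching and orthogonal vectors all appear to need polynomial update time. Bhattacharya, Nanongkai and Saranurak [SODA 2020] proposed to classify dynamic problems by the cost of \emph{verifying} their answers. We answer two questions raised by their theory.

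\textbf{What can be verified with interaction?}
We prove a dynamic analogue of $\mathsf{IP}=\mathsf{PSPACE}$. In particular, every dynamic problem whose answer is computable in polylogarithmic space, including all those above, can be verified in \emph{polylogarithmic worst-case time per update}. The result is unconditional. The verifier keeps no secrets, and the prover may be unbounded and may choose the updates. The main ingredient is an encoding of length $n\polylog n$ on which any polylogarithmic-space statement can be checked interactively in $\polylog n$ time. Previous encodings lose a superpolylogarithmic factor in the length or in the verification time.

\textbf{Is dynamic connectivity in $\dy{coNP}$?}
It is. Consequently, dynamic orthogonal vectors does not reduce to $k$-edge connectivity, for polylogarithmic $k$, unless the dynamic polynomial hierarchy collapses.
\end{abstract}

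\part{Extended Abstract}

\section{Introduction}

A dynamic algorithm preprocesses an instance of size $n$ and then reports the answer after each of a sequence of small updates. The usual goal is polylogarithmic worst-case time per update. For many basic problems this goal is believed to be out of reach \cite{Pat10,AW14,HKNS15}.

Bhattacharya, Nanongkai and Saranurak \cite{BNS20} organized such problems into classes $\dy{P}\subseteq\dy{NP}\subseteq\dy{PH}$. They proved that dynamic orthogonal vectors (OV) is $\dy{NP}$-complete, and they used verification protocols to argue that other problems are not. Interactive proofs were among the directions they left open. In the static setting, interaction greatly extends what can be verified \cite{LFKN92,Sha92}. We ask whether it also does so when the verifier has only polylogarithmic time per update.

\paragraph{Example: Directed Reachability.}
A client inserts and deletes edges of a directed graph. After each update, an untrusted server says whether $s$ can reach $t$. A path certifies a positive answer and a cut certifies a negative one. Both certificates can be large, and one update can change them completely. The client does not even have time to read them.

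The standard remedy is to keep a low-degree extension of the input and run an algebraic protocol on it \cite{GKR15}. But now the client must maintain this encoding, and its redundancy becomes a factor in the update time. Polylogarithmic update time calls for an encoding of length $n\polylog n$, and low-degree extensions with fast verifiers are longer than that.

\paragraph{Our Main Contributions.}
We construct such an encoding and use it to determine the power of dynamic interactive proofs. We also settle a question of \cite{BNS20} about proofs without interaction.

\smallskip\noindent\textbf{(I) What can be verified with interaction?}
Interaction makes \emph{reading} free. Suppose that a dynamic algorithm uses polylogarithmic work space and writes polylogarithmically many bits per update, but reads its memory as often as it likes. Then its answers can be verified in polylogarithmic worst-case time. The converse holds for verifiers whose memory is determined by the updates.

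\smallskip\noindent\textbf{(II) Is dynamic connectivity in $\dy{coNP}$?}
We show that it is. Several results of \cite{BNS20} were conditional on this statement. Our proof adapts the recent framework of Meierhans and Probst Gutenberg \cite{MP25}, with the prover supplying the static step for which no fast algorithm is known.

\paragraph{Paper Organization.}
Section~\ref{sec:results} states the results. Sections~\ref{sec:related} and~\ref{sec:future} discuss related work and open problems, and Section~\ref{sec:overview} outlines the encoding. Part~II proves (I). Part~III proves (II) and can be read independently.

\section{Our Contributions in Detail}\label{sec:results}

As in \cite{BNS20}, an algorithm has polynomial memory and handles polynomially many updates, each described by $\polylog n$ bits. The answer to the initial instance is obtained through an empty first update. Unless a class from \cite{BNS20} is involved, our statements hold both on the uniform word RAM and in the non-uniform bit-probe model (see Section~\ref{sec:models}).

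\subsection{The Classes $\dy{IP}$ and $\dy{PSPACE}$}

\begin{definition}[Class $\dy{IP}$]
A \emph{verifier} preprocesses the initial instance deterministically. After each update it exchanges messages with a prover, and then outputs an answer or $\bot$. Its own messages are fresh random bits, and the whole step takes $\polylog n$ time. After one $\bot$ it outputs $\bot$ forever.

Every instance sequence is assigned a \emph{canonical} memory state. A step is \emph{correct} if it ends with the right answer and the canonical state. A problem is in $\dy{IP}$ if it has a verifier with the following properties.
\begin{enumerate}
\item There is an honest prover with which every step is always correct.
\item Let an unbounded adversary see everything and adaptively choose both the updates and the prover's messages. With probability at least $1-1/n$, every step is correct or ends in $\bot$.
\end{enumerate}
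\end{definition}

Requiring canonical states only makes a verifier harder to construct. We use the requirement for the inclusion $\dy{IP}\subseteq\dy{PSPACE}$.

\begin{definition}[Class $\dy{PSPACE}$]
A problem is in $\dy{PSPACE}$ if it has a deterministic algorithm of the following form. At each step, a procedure with $\polylog n$ work space and no time limit reads the update and the memory. It outputs the answer and a list of $\polylog n$ writes, which are then applied to the memory.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
$\dy{IP}=\dy{PSPACE}$. Moreover, this class contains $\dy{PH}$.
\end{theorem}

The following case needs no dynamic algorithm at all.

\begin{corollary}\label{cor:static}
Suppose that the answer is computable in $\polylog n$ space from the initial instance and the list of updates so far. Then the problem has a verifier with $n\polylog n$ preprocessing time and $\polylog n$ worst-case update time. If the answer is computable in logspace-uniform $\mathsf{NC}$, then the honest prover can be taken to run in polynomial time.
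\end{corollary}

The $\mathsf{NC}$ case includes reachability, strong connectivity, exact distances and diameter in unweighted graphs, triangle counting, matrix rank, $uMv$, 3SUM, subgraph connectivity, Chan's subset union problem and OV. The first part also covers the exact size of a maximum matching, since matching is in uniform quasi-$\mathsf{NC}$ \cite{ST17}.

\subsection{A Nearly Linear Encoding for Interactive Proofs}

Our main technical result is static. Here $N$ is an upper bound on all lengths.

\begin{theorem}\label{thm:code}
There is an encoding that maps each $x\in\{0,1\}^{\ell}$, $\ell\le N$, to a string $\Enc(x)$ of length $\ell\polylog N$ in time $\ell\polylog N$, and has the following property.

Let $f(u,x)$ be computable in $\polylog N$ space, where $|u|\le\polylog N$. Then the claim $f(u,x)=1$ has a public-coin interactive proof with perfect completeness and soundness error $1/N$. Its verifier has random access to $\Enc(x)$ and runs in $\polylog N$ time. The same holds if $x$ is a concatenation of $\polylog N$ strings that are encoded separately.
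\end{theorem}

The encoding does not depend on $f$. The verifier reads every message in full, so the prover never commits to a long string.

\subsection{One Message per Update}

The interaction can be spread over later updates.

\begin{corollary}\label{cor:lag}
Consider verifiers that send one random string and receive one message per update.
\begin{enumerate}
\item Every problem in $\dy{PSPACE}$ has such a verifier that certifies each answer $\polylog n$ updates later.
\item Some $\dy{NP}$-hard problem has such a verifier that certifies both YES and NO answers with no delay.
\end{enumerate}
\end{corollary}

In \cite{BNS20}, membership in $\dy{AM}\cap\dy{coAM}$ serves as evidence against $\dy{NP}$-hardness. Those classes require completeness for every prover that greedily maximizes a \emph{reward} computed by the verifier. Our prover is not of this kind, so we do not contradict that work. Item~2 does show that the evidence depends on the reward condition. With ordinary completeness, the intersection contains an $\dy{NP}$-hard problem.

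\subsection{Connectivity Problems}

\begin{theorem}\label{thm:conn}
Dynamic connectivity is in $\dy{NP}\cap\dy{coNP}$.
\end{theorem}

It is shown in \cite{BNS20} that if connectivity is in $\dy{coNP}$, then bipartiteness and $k$-edge connectivity, for $k\le\polylog n$, are in $\dy{NP}\cap\dy{coNP}$. It is also shown there that a $\dy{P}$-reduction from OV to a decision problem in this class implies $\dy{PH}=\dy{NP}\cap\dy{coNP}$. Hence we get the following.

\begin{corollary}
Bipartiteness and $k$-edge connectivity, for $k\le\polylog n$, are in $\dy{NP}\cap\dy{coNP}$. Dynamic OV has no $\dy{P}$-reduction to either of them unless $\dy{PH}=\dy{NP}\cap\dy{coNP}$.
\end{corollary}

\section{Related Work}\label{sec:related}

\paragraph{Proofs about encoded inputs.}
Interactive proofs whose verifier queries an encoded input are called \emph{holographic} \cite{GR17}. The protocol of Goldwasser, Kalai and Rothblum \cite{GKR15} is holographic for the low-degree extension. With a polylogarithmic verifier, this encoding is longer than the input by a factor $n^{\Omega(1/\log\log n)}$.

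The closest work on short encodings that we know is by Sahraei, Maddah-Ali and Avestimehr \cite{SMA19}. For polynomial evaluation, they obtain a table of size $n^{1+O(1/\log\log n)}$ and verification time $n^{O(1/\log\log n)}$. Balancing the parameters of such tensor constructions gives overhead $2^{O(\sqrt{\log n})}$. Theorem~\ref{thm:code} makes both overheads polylogarithmic. PCPs of nearly linear length \cite{BS08,GJ26} do not give this, because they need a long proof that is fixed before it is queried.

\paragraph{Changing inputs.}
Streaming interactive proofs \cite{CTY11} maintain the low-degree extension at a secret point, and a query uses up the secret. Memory delegation \cite{CKLR11} supports repeated queries under cryptographic assumptions. Our verifier has polynomial memory, as a dynamic algorithm does, and it needs neither secrets nor assumptions.

\paragraph{Techniques we build on.}
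We use the multiplicity codes of Kopparty, Saraf and Yekhanin \cite{KSY14}, whose fast encoding was studied by Coxon \cite{Cox19}, and the distance amplification of Alon, Edmonds and Luby \cite{AEL95}. Kopparty, Meir, Ron-Zewi and Saraf \cite{KMRS17} combined the two to build locally correctable codes. Our new step is an amplification that still works inside the small subspace that a prover can describe in one message. Losing only a constant factor per polynomial reduction in size is the pattern of Ben-Sasson and Sudan \cite{BS08}. Changing codes through sumcheck is in the spirit of \cite{RR20}. We make the encoding dynamic by the worst-case logarithmic method \cite{BS80,OvL81}.

\paragraph{Connectivity.}
Polylogarithmic worst-case update time is known with randomization \cite{KKM13,MP25,MPY26}. Meierhans and Probst Gutenberg \cite{MP25} reduce the deterministic case to computing a low-congestion sparsifier in nearly linear time. The key idea of Part~III is theirs: the repairs caused by a deletion add up over the levels instead of multiplying. Our cycle peeling is a form of short cycle decomposition \cite{CGPSSW18} and of the decongestion lemma of \cite{FH21}.

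\section{Future Directions}\label{sec:future}

We do not resolve whether $\dy{P}=\dy{NP}$, or whether connectivity is in $\dy{P}$. Three further questions concern our protocol. Its polylogarithmic factors are large, and we have not tried to reduce them; can the encoding have linear length? Can the delay in Corollary~\ref{cor:lag}(1) be removed? Can the honest prover be about as fast as the best dynamic algorithm for the problem?

\section{An Overview of the Encoding}\label{sec:overview}

Standard arithmetization turns a small-space claim about $x$ into linear claims about $x$. We then apply one \emph{stage} repeatedly. A stage encodes a string of length $\ell$ as blocks of length at most $\ell^{4/5}$, with total length $O(\ell)$. It turns a false linear claim about the string, with constant probability, into a false linear claim about \emph{one} block. After $O(\log\log N)$ stages the block is short enough to read. The constant losses multiply to $\polylog N$.

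For a stage, view the string as a polynomial in $O(\log N)$ variables, and store its low-order derivatives at all points. Sumcheck forces a cheating prover to lie about one value of the polynomial. It must then also lie about the restriction to a subspace of constant dimension through that point. The difficulty is that constant rate forces a high degree. The false restriction may disagree with only a $1/\log N$ fraction of the stored symbols in the subspace. Losing such a factor at every stage is too much.

We therefore read each evaluation point $(a,b)$ as a \emph{line} $\{(t,a+tb)\}$. Its symbol is spread along the line by a Reed--Solomon code, and a block collects everything that lands on one point. A lie now spoils most points on a $1/\log N$ fraction of the lines of a subspace. These lines cover most points of the subspace, so one random block exposes the lie.

\part{The Proof of $\dy{IP}=\dy{PSPACE}$}

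\section{The Models and Standard Tools}\label{sec:models}

In the uniform setting, algorithms run on the word RAM and preprocessing takes polynomial time. In the bit-probe setting, preprocessing is arbitrary, and every procedure may also consult a fixed table of size $2^{\polylog n}$. For polylogarithmic time this is the decision-tree model of \cite{BNS20}. Our proofs apply to both settings.

A protocol \emph{reduces} one claim to another \emph{with error $\varepsilon$} if its verifier either rejects or outputs the second claim, and the following hold. A true claim and an honest prover always lead to a true claim. A false claim leads to a true claim with probability at most $\varepsilon$, whatever the prover does. All protocols below use public coins.

\begin{fact}[Sumcheck \cite{LFKN92}]\label{f:sum}
Let $Q$ be a polynomial in $\nu$ variables over a finite field $\K$, with individual degrees at most $d$, and let $H\subseteq\K$. A claim about $\sum_{z\in H^\nu}Q(z)$ reduces, with error $\nu d/|\K|$, to a claim about $Q(z)$ for one $z\in\K^\nu$. The verifier does not access $Q$ and runs in time $\poly(\nu,d,|H|,\log|\K|)$.
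\end{fact}

\begin{fact}[$\mathsf{IP}=\mathsf{PSPACE}$ \cite{Sha92}]\label{f:shamir}
A statement about $\polylog N$ explicit bits that is decidable in $\polylog N$ space can be verified in $\polylog N$ time, with perfect completeness and any prescribed error $2^{-\polylog N}$.
\end{fact}

In the bit-probe setting, the verifier simply looks such a statement up in its table.

\begin{fact}[\cite{DKSS13}]\label{f:mult}
Let $Q\ne0$ be a polynomial over $\F_q$ in $\nu$ variables, of total degree at most $d$. Then $Q$ vanishes with multiplicity at least $s$ on at most a $d/(sq)$ fraction of $\F_q^\nu$.
\end{fact}

The next fact is used only to bound the prover's time in Corollary~\ref{cor:static}.

\begin{fact}[\cite{GKR15}; see also \cite{RVW13}]\label{f:gkr}
Consider $O(\log N)$-space uniform circuits of size $\poly(N)$ and depth $\polylog N$. A claim about the output reduces, with error $1/2$, to a claim about one value of the low-degree extension of the input over a field of characteristic two. The verifier does not read the input and runs in $\polylog N$ time. The honest prover runs in $\poly(N)$ time.
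\end{fact}

\section{The Encoding}

\subsection{Parameters}

Assume $N\ge4$, and put
\[
L=\lceil\log_2N\rceil,\qquad h=L^2,\qquad s=L^2+2L,\qquad \delta=\frac1{L+2}.
\]
Let $q$ be the least power of two with $q\ge\max(2^{30},L^4)$. Let $\F=\F_q$ and $\E=\F_{q^4}$. Both fields have size $\polylog N$. Note that $h^2\le q$ and $s\le q$.

A \emph{linear claim} about $x\in\F^\ell$ is an equation $\langle\omega,x\rangle=v$. We require that the verifier holds a $\polylog N$-bit description from which each entry of $\omega\in\F^\ell$ is computable in $\polylog N$ space.

For a polynomial $Q$ and a point $y$, let $\Jet(Q,y)$ be the sum of the terms of $Q(y+Z)$ that have total degree less than $s$ in $Z$. It is zero exactly when $Q$ vanishes at $y$ with multiplicity at least $s$.

\begin{lemma}[One stage]\label{lem:stage}
Let $q^4<\ell\le N$. There is a linear map, computable in time $\ell\polylog N$, from $x\in\F^\ell$ to a family of blocks. The blocks have a common length of at most $\ell^{4/5}$, and their total length is at most $60\ell$.

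Any linear claim about $x$ reduces, with error $2/3$, to a linear claim about one block. The verifier runs in $\polylog N$ time and reads neither $x$ nor the blocks.
\end{lemma}

The next three subsections prove this lemma.

\subsection{The Blocks}

For $0\le e<q^2$, define
\[
g_e(X)=(X^q-X)^{\lfloor e/q\rfloor}\,X^{e\bmod q}.
\]
This polynomial has degree $e$. The \emph{height} of a tuple $(e_1,\dots,e_M)$ is $\sum_i\lfloor e_i/q\rfloor$. Exactly $q^M\binom{h-1+M}{M}$ tuples have height less than $h$. Put
\[
K_m=\frac q4\,q^{2m}\binom{h-1+2m}{2m}.
\]
The binomial coefficient counts the tuples of $2m$ nonnegative integers with sum less than $h$. Each additional coordinate multiplies this count by at most $h$. Since $h^2\le q$, we get $K_m\le q^{3m+1}$ and $K_{m+1}\le q^3K_m$.

Let $m\ge1$ be the largest integer with $K_m\le\ell$. Put $M=2m$ and $w=\lceil\ell/K_m\rceil$. Then
\[
M\le L,\qquad w\le q^3,\qquad wK_m\le2\ell.
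\]
Pad $x$ with zeros and split it into $K_m$ vectors $x_{k,e}\in\F^w$. Here $0\le k<q/4$, and $e$ ranges over the $M$-tuples of height less than $h$. Define the vector-valued polynomial
\[
P(T,Y_1,\dots,Y_M)=\sum_{k,e}x_{k,e}\,T^k\prod_{i=1}^Mg_{e_i}(Y_i).
\]
Its degree in $T$ and its total degree in the other variables satisfy
\begin{equation}\label{eq:deg}
\deg_TP<q/4,\qquad \deg_YP<(h+L)q=(1-\delta)sq.
\end{equation}

There is one block for each $(t,c)\in\F\times\F^m$. It consists of the coefficients of
\[
\Jet\bigl(P(t,\cdot),(a,b)\bigr)\qquad\text{for all }a,b\in\F^m\text{ with }a+tb=c.
\]

\paragraph{Length.}
Every triple $(t,a,b)$ belongs to exactly one block, and all blocks have the same length. The total length is
\[
wq^{M+1}\binom{s-1+M}{M}
=4wK_m\prod_{i=0}^{M-1}\frac{s+i}{h+i}
\le8\ell\Bigl(1+\frac2L\Bigr)^{L}\le60\ell.
\]
Since $\ell<K_{m+1}\le q^{4(m+1)}$, the number of blocks is $q^{m+1}>\ell^{1/4}$. So a block has length at most $60\ell^{3/4}$. This is at most $\ell^{4/5}$, because $\ell>q^4\ge2^{120}$.

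\paragraph{Encoding time.}
First substitute each $t\in\F$ for $T$, in total time $\ell\polylog N$. Now fix $t$. For $0\le i\le M$, let $A_i$ be the array indexed by
\[
(y_1,j_1),\dots,(y_i,j_i),\ e_{i+1},\dots,e_M
\]
whose entry is the coefficient of $\prod_{l\le i}Z_l^{j_l}\prod_{l>i}g_{e_l}(Y_l)$ in
\[
P(t,\,y_1+Z_1,\dots,y_i+Z_i,\,Y_{i+1},\dots,Y_M).
\]
We keep only the entries with $\sum_{l\le i}j_l+\sum_{l>i}\lfloor e_l/q\rfloor<s$. For every $i$ there are exactly $q^M\binom{s-1+M}{M}$ of them. They can be ranked and unranked in $\polylog N$ time using binomial coefficients.

The array $A_0$ is known, and $A_M$ lists the jets. For $y\in\F$, the polynomial
\[
g_e(y+Z)=(Z^q-Z)^{\lfloor e/q\rfloor}(y+Z)^{e\bmod q}
\]
is divisible by $Z^{\lfloor e/q\rfloor}$. So a kept entry of $A_i$ is a linear combination of the entries of $A_{i-1}$ that have $\lfloor e_i/q\rfloor\le j_i$ and the same other indices. There are at most $sq$ such entries, and all of them are kept. Thus each entry costs $\polylog N$ time, and the total is $\ell\polylog N$.

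\subsection{Amplifying a Lie}

\begin{lemma}\label{lem:amp}
Let $\Delta(T,\alpha,\beta)\ne0$ be a polynomial over $\F$, where $\alpha$ and $\beta$ are $r$-tuples of variables. Suppose that its degree in $T$ is less than $q/4$, and its total degree in $(\alpha,\beta)$ is at most $(1-\delta)sq$. Call $(t,\gamma)\in\F\times\F^r$ \emph{exposed} if there are $\alpha,\beta\in\F^r$ with
\[
\alpha+t\beta=\gamma\qquad\text{and}\qquad\Jet\bigl(\Delta(t,\cdot),(\alpha,\beta)\bigr)\ne0.
\]
Then more than half of all pairs $(t,\gamma)$ are exposed.
\end{lemma}

\begin{proof}
Choose $(\alpha,\beta)$ uniformly at random. Let $X$ be the fraction of $t\in\F$ for which $(t,\alpha+t\beta)$ is exposed.

Write $\Delta=\sum_kT^k\Delta_k$ and fix $k$ with $\Delta_k\ne0$. By Fact~\ref{f:mult}, we have $\Jet(\Delta_k,(\alpha,\beta))\ne0$ with probability at least $\delta$. In that case some coefficient of $\Jet(\Delta(T,\cdot),(\alpha,\beta))$ is a nonzero polynomial in $T$ of degree less than $q/4$. Hence
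\[
\Pr[X>3/4]\ge\delta.
\]

On the other hand, the points $\alpha+t\beta$, for $t\in\F$, are uniform and pairwise independent. So the mean of $X$ is the fraction $\mu$ of exposed pairs, and its variance is at most $1/(4q)$. If $\mu\le1/2$, then Chebyshev's inequality gives $\Pr[X>3/4]\le4/q<\delta$, a contradiction.
\end{proof}

\subsection{The Protocol for One Stage}

Let the claim be $\langle\omega,x\rangle=v$. Pad and index $\omega$ in the same way as $x$. Fix $H\subseteq\E$ with $|H|=q^2$. The $g_e$ form a basis of the polynomials of degree less than $q^2$, so the matrix $(g_e(z))_{e,\,z\in H}$ is invertible. We can therefore compute, in $\polylog N$ time, polynomials $g^*_e$ over $\E$ of degree less than $q^2$ with
\[
\sum_{z\in H}g_e^*(z)g_{e'}(z)=\begin{cases}1&e=e',\\0&e\ne e'.\end{cases}
\]
Define
\[
W(T,Y)=\sum_{k,e}\omega_{k,e}\,g_k^*(T)\prod_{i=1}^Mg^*_{e_i}(Y_i).
\]
Since $T^k=g_k(T)$ for $k<q$, we have
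\begin{equation}\label{eq:sum}
\langle\omega,x\rangle=\sum_{z\in H^{M+1}}\langle W(z),P(z)\rangle.
\end{equation}
The protocol has four steps. The verifier rejects whenever a check fails.

\begin{enumerate}
\item Run sumcheck over $\E$ on \eqref{eq:sum}. This gives a claim $\langle W(z),P(z)\rangle=v'$ at one point $z=(\tau,a^*,b^*)\in\E\times\E^m\times\E^m$.

\item The prover sends $W(z)$. This value does not depend on $x$, and it is a sum of at most $N$ terms that are computable in $\polylog N$ space. Check it by Fact~\ref{f:shamir} with error $1/q$.

\item Let $\theta=(\theta_1,\dots,\theta_4)$ be a basis of $\E$ over $\F$. Write $a^*=\sum_i\theta_i\lambda_i$ and $b^*=\sum_i\theta_i\lambda_{4+i}$ with $\lambda_1,\dots,\lambda_8\in\F^m$. Let $\Lambda\in\F^{m\times8}$ have these columns. Then $a^*=\Lambda\alpha^*$ and $b^*=\Lambda\beta^*$, where $\alpha^*=(\theta,0)$ and $\beta^*=(0,\theta)$. Put
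\[
R(T,\alpha,\beta)=P(T,\Lambda\alpha,\Lambda\beta).
\]
This polynomial has $17$ variables and coefficients in $\F^w$, and it obeys the degree bounds \eqref{eq:deg}. So it has $\polylog N$ coefficients. The prover sends a polynomial $R'$ of this form, supposedly $R$. The verifier checks that $\langle W(z),R'(\tau,\alpha^*,\beta^*)\rangle=v'$.

\item The verifier picks $(t,\gamma)\in\F\times\F^8$ uniformly. Consider the equations
\begin{equation}\label{eq:sys}
\Jet\bigl(R(t,\cdot),(\alpha,\beta)\bigr)=\Jet\bigl(R'(t,\cdot),(\alpha,\beta)\bigr)
\end{equation}
for the $q^8$ pairs with $\alpha+t\beta=\gamma$. The verifier can compute the right side. The left side arises from $\Jet(P(t,\cdot),(\Lambda\alpha,\Lambda\beta))$ by the linear substitution $Z=(\Lambda Z',\Lambda Z'')$. That jet lies in block $(t,\Lambda\gamma)$, because $\Lambda\alpha+t\Lambda\beta=\Lambda\gamma$.

Comparing coefficients thus turns \eqref{eq:sys} into $\polylog N$ linear equations about this one block. The verifier outputs a uniformly random $\F$-linear combination of them.
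\end{enumerate}

The coefficient vector of the output is described by $\Lambda$, $t$, $\gamma$ and the random multipliers. To compute one entry, it suffices to expand products of fewer than $s$ linear forms in $16$ variables. This takes $\polylog N$ time. So the output is a linear claim. Its description does not involve $\omega$, so descriptions do not grow from stage to stage.

\paragraph{Correctness.}
A true claim and an honest prover clearly lead to a true claim. Suppose that the initial claim is false. Step~1 produces a true claim with probability at most $2q^2(M+1)/q^4\le1/q$. Step~2 accepts a wrong value with probability at most $1/q$.

If neither event occurs, then the check in Step~3 passes only if $R'\ne R$. Apply Lemma~\ref{lem:amp} to a nonzero coordinate of $R'-R$. With probability more than $1/2$, one of the equations \eqref{eq:sys} is false. The random combination is then true with probability $1/q$. The total error is at most $1/2+3/q<2/3$. This proves Lemma~\ref{lem:stage}.\qed

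\subsection{Recursion}

View a binary string $x$ as a vector over $\F$. If its length is at most $q^4$, let $\Enc(x)=x$. Otherwise apply Lemma~\ref{lem:stage}, encode every block recursively, and concatenate the results.

The logarithm of the length shrinks by a factor of $4/5$ or better at each stage. So the depth is $D=O(\log\log N)$. The encoding has at most $60^D\ell=\ell\polylog N$ symbols, and it is computed in time $\ell\polylog N$.

\begin{lemma}\label{lem:linear}
With random access to $\Enc(x)$, a linear claim about $x$ can be verified in $\polylog N$ time, with perfect completeness and error $N^{-2}$.
\end{lemma}

\begin{proof}
Apply the protocol of Lemma~\ref{lem:stage} at each of the $D$ stages. Then read the final block and check the final claim directly. A false claim is rejected with probability at least $3^{-D}=1/\polylog N$. Repeat the whole test $O(3^D\log N)$ times in sequence.
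\end{proof}

\subsection{Proof of Theorem~\ref{thm:code}}

It remains to reduce $f(u,x)=1$ to linear claims. This is the usual arithmetization of repeated squaring.

Fix $u$. Represent the configurations of the machine for $f$ by strings in $\{0,1\}^\sigma$, where $\sigma=\polylog N$. Assume that halting configurations are fixed points and that only one of them accepts. Let $A$ be the transition matrix on input $x$. Each row contains a single $1$. So over any field, $f(u,x)$ is the entry of $A^{2^\sigma}$ indexed by the initial and the accepting configuration.

Take a field $\K$ of characteristic two with $4\sigma^2N^2\le|\K|\le\poly(N)$. (The irreducible polynomials $X^{2\cdot3^k}+X^{3^k}+1$ give one explicitly.) Let $\tilde A_i$ be the multilinear extension of $A^{2^i}$ over $\K$. Then
\[
\tilde A_{i+1}(y,y')=\sum_{c\in\{0,1\}^\sigma}\tilde A_i(y,c)\,\tilde A_i(c,y').
\]
Sumcheck reduces a claim about the left side to a claim about one product $\tilde A_i(y,c^*)\tilde A_i(c^*,y')$. The prover sends the restriction of $\tilde A_i$ to the parametrized line through these two points, a polynomial of degree at most $2\sigma$. The verifier checks the product and picks a random point on the line. This gives a claim about one value of $\tilde A_i$, with error $4\sigma/|\K|$. After $\sigma$ iterations we have a claim about one value $\tilde A_0(y,y')$, with total error at most $N^{-2}$.

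Each entry of $A$ depends on at most one bit of $x$, and so it is affine in $x$. Hence
\[
\tilde A_0(y,y')=\kappa_0+\sum_j\kappa_jx_j,
\]
where each $\kappa_j\in\K$ is computable in $\polylog N$ space by summing over pairs of configurations. The prover supplies $\kappa_0$, which is checked by Fact~\ref{f:shamir} with error $N^{-2}$. The $x_j$ are bits. So, in a basis of $\K$ over $\F_2$, the remaining equation splits into $O(\log N)$ linear claims with coefficients in $\F_2\subseteq\F$.

If $x$ is encoded in several parts, the prover states the contribution of each part, and the verifier checks the sums. Finally, all the linear claims are verified by Lemma~\ref{lem:linear}. The total error is at most $3N^{-2}\le1/N$.\qed

\section{From Static to Dynamic}

\subsection{$\dy{PSPACE}\subseteq\dy{IP}$}\label{sec:dyn}

Let $\mathcal A$ be a $\dy{PSPACE}$ algorithm that handles $U=\poly(n)$ updates. Let $x_0$ be its memory after preprocessing. Let the \emph{record} $r_t$ be its list of writes at step $t$, padded to a fixed polylogarithmic length. Choose $N=\poly(n)$ larger than both $nU$ and the length of $(x_0,r_1,\dots,r_U)$. The verifier computes $\Enc(x_0)$ during preprocessing.

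\paragraph{Encoding the records.}
A \emph{segment of level $j$} consists of the records with indices in $(e-2^j,e]$, where $e$ is a positive multiple of $2^j$. The verifier encodes this segment during steps $e,\dots,e+2^j-1$, with the work spread evenly. At most one segment per level is in progress. By Theorem~\ref{thm:code}, this costs $\polylog n$ time per step. Finished encodings are never changed.

At the end of step $t$, the finished segments of level $j$ cover the first
\[
p_j=\max\bigl\{0,\ 2^j\bigl(\lfloor(t+1)/2^j\rfloor-1\bigr)\bigr\}
\]
records. We have $p_0=t$ and $p_j-p_{j+1}\in\{0,2^j,2^{j+1}\}$. So $(r_1,\dots,r_t)$ is a concatenation of $O(\log n)$ finished segments.

\paragraph{Handling an update.}
At step $t$, the prover announces the answer and the record $r_t$. Let $u$ consist of $t$, the update and this announcement. Let $x=(x_0,r_1,\dots,r_{t-1})$. Define $f(u,x)=1$ if $\mathcal A$, on the memory described by $x$, produces exactly the announced output.

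The function $f$ is computable in $\polylog n$ space. We simulate $\mathcal A$ and answer each read by scanning the records for the last write to that address, falling back on $x_0$. The verifier checks $f(u,x)=1$ by Theorem~\ref{thm:code}. If the check fails, it outputs $\bot$. Otherwise it appends $r_t$, advances the encodings, erases its scratch space and outputs the answer.

As long as all announcements are true, the memory is a function of the instance sequence. This defines the canonical state. At each step the claim is fixed before the coins that test it are drawn. So, conditioned on any history, a false announcement is accepted with probability at most $1/N$. A union bound gives total error $U/N\le1/n$.

\subsection{$\dy{IP}\subseteq\dy{PSPACE}$}

The algorithm keeps the verifier's canonical state. An \emph{outcome} of a step is an answer other than $\bot$, together with the sorted list of memory bits that have changed. The honest prover forces the correct outcome with probability $1$. No prover can force another outcome with probability $1$. Otherwise, an adversary that is honest until this step would violate soundness.

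The game between the prover and the coins has polylogarithmic length. So a depth-first search decides in $\polylog n$ space whether a given outcome can be forced, keeping the verifier's tentative writes in its work space. The algorithm tries all outcomes and applies the one that can be forced.

\subsection{$\dy{PH}\subseteq\dy{PSPACE}$}\label{sec:ph}

We recall the definitions from \cite{BNS20}. An $\dy{NP}$ verifier is deterministic. At each step it receives a proof of $\polylog n$ bits, and in $\polylog n$ time it outputs a bit and a reward. It never accepts a NO instance. It accepts a YES instance whenever each proof so far has maximized the reward of its step. The class $\dy{coNP}$ consists of the complements. The higher levels of $\dy{PH}$ give the verifier a dynamic oracle, of polynomial size, for a problem in the previous level.

The class $\dy{PSPACE}$ is closed under complement. By induction, it therefore suffices to simulate an $\dy{NP}$ verifier with an oracle in $\dy{PSPACE}$. Store the memories of both the verifier and the oracle's algorithm. At each step, try every proof. A trial makes $\polylog n$ oracle calls and $\polylog n$ writes in total, so its writes fit in the work space. Apply the writes of a trial with maximum reward, and output its bit. This completes the proof of Theorem~\ref{thm:main}.\qed

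\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:static}]
In Section~\ref{sec:dyn}, let $x_0$ be the initial instance and let $r_t$ be the $t$-th update. Preprocessing only computes $\Enc(x_0)$. This proves the first part.

In the $\mathsf{NC}$ case, replace repeated squaring by Fact~\ref{f:gkr}, padding the input with zeros to a fixed length. A value of the low-degree extension is linear in the input, and its coefficients are computable in $\polylog N$ \emph{time}. The claims output by Lemma~\ref{lem:stage} have this property too. So every value $W(z)$ is computed by $O(\log N)$-space uniform circuits of size $\poly(N)$ and depth $\polylog N$, from an input that the verifier holds. Thus Fact~\ref{f:gkr} can also replace Fact~\ref{f:shamir}. Sequential repetition restores the error bounds.

The sum \eqref{eq:sum} has at most $q^2N^2$ terms, and $R$ is found by direct substitution. Hence the prover computes every message in polynomial time.
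\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lag}]
Let $\rho=\polylog n$ exceed the number of rounds in Theorem~\ref{thm:code}.

For Item~1, append each announced record at once. Run the protocol that checks it over the next $\rho$ steps, one round per step. At most $\rho$ protocols are active at a time. They use independent coins, and the encodings they read do not change. Output the answer for step $t$ once the protocols of steps $1,\dots,t$ have all accepted. The error bound is as before.

For Item~2, add a counter in $\{0,\dots,\rho\}$ to the instances of dynamic OV. An ordinary update resets the counter to $0$. A new update, \emph{tick}, increases it by one, up to $\rho$. The answer is YES if and only if the counter equals $\rho$ and the OV answer is YES. Dynamic OV reduces to this problem by following each update with $\rho$ ticks, so the problem is $\dy{NP}$-hard.

The verifier computes the initial OV answer during preprocessing. It then runs the verifier of Item~1 for OV, treating ticks as empty updates. When the counter is below $\rho$, it answers NO. Otherwise the current OV answer has already been certified.
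\end{proof}

\part{Verifying Connectivity Without Interaction}

\section{Dynamic Connectivity Is in $\dy{coNP}$}

We describe a deterministic algorithm that maintains a spanning forest in $\polylog n$ worst-case time. It may \emph{request} a cycle of length $O(\log n)$ in a stored graph that is guaranteed to contain one. The prover will answer these requests.

Let $G_t$ be the edge set at time $t$. Every insertion creates a new edge, so a deleted edge never returns. We store insertion and deletion times. For edge sets on the fixed vertex set, $A\sim B$ means that they have the same connected components.

\subsection{Repair Schemes}

\begin{definition}
A \emph{repair scheme} for a graph $H$ consists of a forest $S\subseteq H$ and lists $R(e)\subseteq H$, for $e\in H$, such that
\[
(S\cup R(D))\setminus D\ \sim\ H\setminus D\qquad\text{for all }D\subseteq H.
\]
Here $R(D)=\bigcup_{e\in D}R(e)$, and we put $R(e)=\emptyset$ for $e\notin H$. The \emph{width} is $\max_e|R(e)|$.
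\end{definition}

Taking $D=\emptyset$ shows that $S$ is a spanning forest. A \emph{peeling round} chooses edge-disjoint cycles and removes one edge $f_C$ from each chosen cycle $C$.

\begin{lemma}\label{lem:peel}
Suppose that $k$ peeling rounds turn $H$ into a forest $S$. Let $R(e)$ consist of the edges $f_C$ over all chosen cycles $C$ that contain $e$. Then $(S,R)$ is a repair scheme of width at most $k$.
\end{lemma}

\begin{proof}
Let $H_i$ be the graph after $i$ rounds, and let $B=(S\cup R(D))\setminus D$. We show by downward induction on $i$ that $B$ connects the endpoints of every edge in $H_i\setminus D$. This is clear for $H_k=S$. Let $f_C\notin D$ be removed from $H_i$. If $C$ meets $D$, then $f_C\in B$. Otherwise $C-f_C$ is a path in $H_{i+1}\setminus D$, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{lem:rounds}
With requests, a multigraph with $k\le\poly(n)$ edges can be peeled to a forest in $O(\log^2n)$ rounds and $k\polylog n$ time.
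\end{lemma}

\begin{proof}
In each round, take a copy of the current graph. Repeatedly delete vertices of degree at most one, and suppress loopless vertices of degree two. This preserves the cycles. Each remaining component is a single loop or has minimum degree at least three. Choose all the single loops.

Suppose that the other components have $k'$ edges. Then they have at most $2k'/3$ vertices. While fewer than $k'/6$ of these edges lie on chosen cycles, the unused edges have average degree more than $5/2$. So they contain a loop, two parallel edges, or, by the Moore bound for irregular graphs \cite{AHL02}, a cycle of length $O(\log n)$. Request such a cycle and choose it.

In the end, cycles of length $O(\log n)$ cover at least a sixth of the reduced graph. That graph has at least as many edges as the dimension of the cycle space. So the round lowers this dimension by an $\Omega(1/\log n)$ fraction, and it takes $k\polylog n$ time.
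\end{proof}

We store forests in link-cut trees \cite{ST83} together with Euler tour trees \cite{HK99}, rooting each tree at the start of its tour. This supports links, cuts, parents, lowest common ancestors and preorder intervals in $\polylog n$ worst-case time. We keep their memory in a binary trie with path copying. So every old version stays available, at a logarithmic overhead.

\begin{lemma}\label{lem:local}
Let $S_0$ be a stored forest and $X$ a set of additional edges. With requests, we can build a repair scheme of width $O(\log^2n)$ for $S_0\cup X$ in time $(|X|+1)\polylog n$. Its forest is stored, and each list can be retrieved in $\polylog n$ time.
\end{lemma}

\begin{proof}
Mark the endpoints of $X$ and sort them by tree and preorder. Also mark the lowest common ancestor of each consecutive pair in the same tree. The marked set is now closed under lowest common ancestors. Join each marked vertex to its nearest marked proper ancestor, if there is one. This gives $O(|X|)$ internally disjoint paths. The other edges of $S_0$ lie on no cycle of $S_0\cup X$.

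Apply Lemma~\ref{lem:rounds} to the multigraph that consists of $X$ and one edge per path. Whenever the edge of a path is removed, remove the lowest edge of that path. This is a peeling of $S_0\cup X$, so Lemma~\ref{lem:peel} applies. The final forest arises from $S_0$ by $O(|X|)$ cuts and links.

All edges of a path have the same list. To locate the edge from $v$ to its parent in $S_0$, use binary search to find the first marked vertex in the subtree of $v$. The edge lies on the path going up from that vertex, if the vertex and its path exist. Otherwise its list is empty.
\end{proof}

\subsection{Advancing a Repair Scheme}

\begin{lemma}\label{lem:advance}
Let $(S,R)$ be a repair scheme for $G_\tau$, and let $\tau'>\tau$. Put $D=G_\tau\setminus G_{\tau'}$ and $I=G_{\tau'}\setminus G_\tau$. Let $(S',R')$ be a repair scheme for
\[
H=\bigl((S\cup R(D))\setminus D\bigr)\cup I.
\]
Then $S'$, with the lists $R''(e)=R'(e)\cup(R(e)\setminus D)$, is a repair scheme for $G_{\tau'}$.
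\end{lemma}

\begin{proof}
Let $D'\subseteq G_{\tau'}$, and put $J=D\cup D'$. Then
\begin{align*}
(S'\cup R''(D'))\setminus D'
&=\bigl((S'\cup R'(D'))\setminus D'\bigr)\cup\bigl(R(D')\setminus J\bigr)\\
&\sim(H\setminus D')\cup\bigl(R(D')\setminus J\bigr)\\
&=\bigl((S\cup R(J))\setminus J\bigr)\cup(I\setminus D')\\
&\sim(G_\tau\setminus J)\cup(I\setminus D')\ =\ G_{\tau'}\setminus D'.\qedhere
\end{align*}
\end{proof}

Suppose that $R$ has polylogarithmic width and retrieval time. Then $H$ is the forest $S\setminus D$ plus $(\tau'-\tau)\polylog n$ edges. By Lemma~\ref{lem:local}, advancing takes $(\tau'-\tau)\polylog n$ time. The lists $R''(e)$ are evaluated on demand. The width and the retrieval time each grow by an \emph{additive} polylogarithmic term.

\subsection{Proof of Theorem~\ref{thm:conn}}

Preprocessing builds a repair scheme for $G_0$, finding short cycles by breadth-first search. For each $j\ge0$ and each positive multiple $\tau$ of $2^j$, we build a scheme of \emph{level $j$} for $G_\tau$ during steps $\tau,\dots,\tau+2^j-1$. We advance it from the latest scheme of level $j+1$ that was finished before step $\tau$, or from the initial scheme if there is none. The time gap is less than $2^{j+2}$.

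There are $O(\log n)$ levels. So every scheme is $O(\log n)$ advances away from the initial one. Its width is $O(\log^3n)$, and its retrieval time is polylogarithmic. Building a scheme of level $j$ therefore takes $2^j\polylog n$ time, which we spread evenly over its $2^j$ steps. Each step takes $\polylog n$ time in total. The scheme of level $0$ for $G_t$ is finished within step $t$, and its spanning forest gives the answer.

The proof for a step is the list of cycles requested during that step. The verifier checks each cycle when it is used. The reward is $1$ if all requests are answered validly, and $0$ otherwise. After an invalid answer, the $\dy{NP}$ verifier says NO forever, and the $\dy{coNP}$ verifier says YES forever. Until then both give the correct answer, so both are sound.

Every request has a valid answer. Hence a reward-maximizing proof sequence never contains an invalid one, and both verifiers are complete.\qed

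\end{document}
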